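\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Hameo}{\mathrm{Hameo}}
\newcommand{\Cal}{\mathrm{Cal}}
\newcommand{\Ru}{\mathrm{Ru}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Prequantum rotation numbers and homeomorphism groups of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
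Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith proved that the
hameomorphism group of the sphere, and the kernel of the Calabi homomorphism on
the hameomorphism group of the disc, surject onto $\R$. We give a short proof
which uses neither Floer homology nor holomorphic curves. The link spectral
invariants are replaced by the winding number of a determinant of periods of
one-forms, and the key estimate is an integration by parts. The same
construction extends the Calabi homomorphism to all compactly supported
area-preserving homeomorphisms of the disc, and so gives an elementary proof of
the simplicity conjecture.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Hameomorphisms of the disc and the sphere}

By Banyaga's theorem \cite{Ban}, the group $\Ham(\bS^2,\omega)$ is simple, and
so is the kernel of the Calabi homomorphism on
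$\Diff_{\mathrm c}(\D^2,\omega)$. Oh and M\"uller \cite{OM} introduced a
continuous counterpart of the Hamiltonian group, the group $\Hameo$ of
\emph{hameomorphisms}, and raised the question of whether it behaves in the same
way. Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith showed that it
does not.

\begin{thm}[{\cite[Thm.~1.2]{Sub}}]\label{thm:main}
Each of the following groups admits a surjective homomorphism to $\R$, and in
particular is not perfect:
\begin{enumerate}
\item the kernel of $\Cal:\Hameo(\D^2,\omega)\to\R$;
\item the group $\Hameo(\bS^2,\omega)$.
\end{enumerate}
\end{thm}

Their proof, like its extension to positive genus by Mak and Trifa \cite{MT},
rests on the link spectral invariants of \cite{QHF}, which are built from
Lagrangian Floer cohomology in symmetric products; see \cite{PS} for related
invariants and \cite{CG} for a survey. The aim of this paper is to prove
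Theorem~\ref{thm:main} by elementary means.

\subsection{Link quasimorphisms without Floer theory}

Give $\bS^2$ area $1$, and let $a:\bS^2\to[0,1]$ be the height function,
normalized so that $\{a\le s\}$ has area $s$. Write $\cH$ for the group of
time-dependent Hamiltonians on $\bS^2$, and $G$ for the $C^0$-closure of
$\Ham(\bS^2,\omega)$ in the homeomorphism group. We deduce
Theorem~\ref{thm:main} from the next statement, which we prove by a direct
construction.

\begin{thm}\label{thm:qm}
There are homogeneous quasimorphisms $\nu_k:\cH\to\R$, $k\ge2$, with the
following properties.
\begin{enumerate}
\item (Defect) The defect of $\nu_k$ is at most $2/k$.
\item (Lagrangian control) If, for $j=1,\dots,k-1$, the Hamiltonian $H$ equals a
constant $c_j$ on $[0,1]\times\{a=j/k\}$, then
\[\nu_k(H)=\frac{c_1+\dots+c_{k-1}}{k-1}.\]
\item ($C^0$-continuity) For $k,l\ge2$ there is a continuous homogeneous
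quasimorphism $\delta_{k,l}:G\to\R$, of defect at most $2/k+2/l$, such that
$\delta_{k,l}(\phi^1_H)=\nu_k(H)-\nu_l(H)$ for all $H\in\cH$.
\end{enumerate}
\end{thm}

\begin{rem}
The homogenized link spectral invariant $\mu_{k-1}$ of \cite{QHF} has the same
properties; for $k=2$ it is the Entov--Polterovich quasimorphism \cite{EP}. We
do not know whether $\nu_k=\mu_{k-1}$, or whether $\nu_k$ is Hofer continuous.
Neither is needed here.
\end{rem}

\subsection{Extensions of Calabi and the two-term Weyl law revisited}

The $\nu_k$ also remove Floer theory from the answer given in \cite{Sub} to a
question of Fathi \cite{Fat}.

\begin{thm}[{\cite[Thm.~1.8]{Sub}}]\label{thm:cal}
There are infinitely many homomorphisms $\Homeo_{\mathrm c}(\D^2,\omega)\to\R$
which restrict to $\Cal$ on $\Diff_{\mathrm c}(\D^2,\omega)$.
\end{thm}

In particular $\Homeo_{\mathrm c}(\D^2,\omega)$ is not simple. This is the
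simplicity conjecture, first proved in \cite{CGHS}. The earlier proofs known to
us, including Edtmair's \cite{Edt}, all use holomorphic curves.

The two-term Weyl law \cite[Thm.~1.3]{Sub} plays no role in our proofs of these
theorems. Since it is of interest in itself, we give a short proof of it in the
last section. That is the only place where Floer-theoretic invariants are used,
and there they are the subject of the statement.

\subsection{Themes of the proof and earlier work}

Hamiltonian isotopies lift to the prequantum line bundle of degree $k$. They
therefore act on the covariantly closed one-forms with values in this bundle,
preserving the indefinite Hermitian form $i\int\alpha\wedge\bar\beta$. The main
observation, Proposition~\ref{prop:key}, is that this form has exactly $k-1$
positive directions, and that these are detected by the periods of $\alpha$ over
the circles $\{a=j/k\}$. A certain determinant of periods therefore never
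vanishes, and $\nu_k$ measures how fast it winds around the origin.

Apart from textbook facts, the proof of Theorem~\ref{thm:main} quotes one
result: the continuity criterion of Entov, Polterovich and Py \cite{EPP}, which
is proved by fragmenting surface diffeomorphisms. The fact that $\Cal$ is well
defined on $\Hameo(\D^2,\omega)$ serves only to give meaning to the first item
of the theorem.

Several ideas come from earlier work. Obtaining a quasimorphism from the winding
of a determinant is modelled on the Maslov quasimorphism; see \cite{BG}. Py
\cite{Py} used lifts to a prequantum circle bundle to construct a Calabi
quasimorphism in genus at least two. Our Hermitian space was suggested by the
work of Gambaudo and Ghys on braids, signatures and the Burau representation
\cite{GG04,GG05}. Indeed, on a sphere with $n>k$ punctures, the cohomology of a
flat line bundle with all local monodromies $e^{2\pi ik/n}$ carries a Hermitian
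form whose signature is $(k-1,n-k-1)$, up to order \cite{DM}; we spread the
curvature evenly over the sphere instead of placing it at the punctures. We have
not found the resulting construction in the literature.

The plan for deducing Theorem~\ref{thm:main} is that of \cite{Sub}: one takes
differences of quasimorphisms at dyadic levels, rescales them to have bounded
defect, and finds a twist map on which they are unbounded. The twist in
\cite{Sub} has an unbounded Hamiltonian, and Sikorav's trick is needed to place
it in $\Hameo$. Ours has a continuous, oscillating Hamiltonian of mean zero. It
lies in the kernel of Calabi by definition, its invariants are computed exactly,
and it handles the disc and the sphere at once.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and states the background we use.
Theorem~\ref{thm:qm} is proved in Section~\ref{sec:qm}, and
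Theorem~\ref{thm:main} in Section~\ref{sec:main}. Sections~\ref{sec:cal}
and~\ref{sec:weyl} treat Theorem~\ref{thm:cal} and the Weyl law.

\section{Preliminaries}\label{sec:prelim}

\subsection{The groups and the Calabi homomorphism}

Away from the poles we use coordinates $(a,\theta)\in(0,1)\times\R/\Z$, in which
$\omega=da\wedge d\theta$. By rescaling and Moser's theorem we may take $\D^2$
to be the hemisphere $\{a\le 1/2\}$. Hamiltonians and homeomorphisms of $\D^2$
are compactly supported in the interior, and are extended to $\bS^2$ by zero and
by the identity respectively.

A smooth function $H:[0,1]\times\bS^2\to\R$ generates an isotopy $\phi_H^t$
through $\omega(X_{H_t},\cdot)=dH_t$. These functions, with no normalization
imposed, form the group $\cH$ under
\[(H\sharp K)_t=H_t+K_t\circ(\phi_H^t)^{-1},\]
and $\phi^t_{H\sharp K}=\phi_H^t\phi_K^t$. By the theorems of Smale and Moser,
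every area- and orientation-preserving diffeomorphism of $\bS^2$ or $\D^2$ is
Hamiltonian, and $\pi_1\Ham(\bS^2,\omega)=\Z/2$; see \cite[Sec.~7.2]{Pol}. On
the disc, $\Cal(\phi^1_H)=\int_0^1\int H_t\,\omega\,dt$.

\begin{defn}[\cite{OM}]\label{def:hameo}
Let $S$ be $\bS^2$ or $\D^2$. A homeomorphism $\psi$ belongs to
$\Hameo(S,\omega)$ if there are an isotopy $(\psi^t)_{t\in[0,1]}$ from $\id$ to
$\psi$ and Hamiltonians $H_N$, supported in a common compact subset of the
interior of $S$, such that $\phi^t_{H_N}\to\psi^t$ in $C^0$, uniformly in $t$,
and $(H_N)$ is Cauchy for the Hofer norm
$\|H\|=\int_0^1(\max H_t-\min H_t)\,dt$.
\end{defn}

Thus $\Hameo(\D^2,\omega)\subset\Hameo(\bS^2,\omega)\subset G$. The homomorphism
appearing in Theorem~\ref{thm:main} is given by
$\Cal(\psi)=\lim_N\Cal(\phi^1_{H_N})$, for any sequence as in the definition
\cite[Thm.~1.4]{QHF}.

\subsection{Quasimorphisms}

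A real function $r$ on a group is a \emph{quasimorphism of defect at most $D$}
if $|r(gh)-r(g)-r(h)|\le D$ for all $g,h$. It is \emph{homogeneous} if
$r(g^n)=nr(g)$ for all $n\in\Z$. The homogenization $\lim_n r(g^n)/n$ is
homogeneous and differs from $r$ by at most $D$, so its defect is at most $4D$.

A homogeneous quasimorphism is conjugation invariant, and additive on commuting
elements. If it vanishes on a normal subgroup $N$, then it descends to the
quotient: for $h\in N$ we have $(gh)^n\in g^nN$, so $n|r(gh)-r(g)|\le D$ for all
$n$.

\begin{thm}[{\cite[Thm.~1.7 and Prop.~1.4]{EPP}}]\label{thm:EPP}
Let $r$ be a homogeneous quasimorphism on $\Ham(\bS^2,\omega)$. Suppose there is
$\varepsilon>0$ such that $r(\phi^1_H)=0$ whenever $H$ is supported in the
interior of a smoothly embedded closed disc of area less than $\varepsilon$.
Then $r$ is $C^0$-continuous and extends to a continuous homogeneous
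quasimorphism on $G$.
\end{thm}

By continuity, the extension obeys the same bound on the defect as $r$.

\subsection{Prequantization}\label{ss:preq}

We recall the classical construction of Kostant and Souriau \cite{Kos}. Let
$E\to\bS^2$ be a Hermitian line bundle with a unitary connection of curvature
$-2\pi i\omega$. For $H\in\cH$, define $\hat\phi_H^t:E_x\to E_{\phi_H^t(x)}$ to
be parallel transport along the trajectory of $x$, multiplied by
\begin{equation}\label{eq:lift}
\exp\Big(2\pi i\int_0^tH_s(\phi_H^s(x))\,ds\Big).
\end{equation}
This unitary bundle map preserves the connection. Indeed, in a local
trivialization with connection $d-2\pi i\lambda$, where $d\lambda=\omega$, it is
given for short times by multiplication by $e^{2\pi iS_t}$, with
$S_t=\int_0^t(\lambda(X_{H_s})+H_s)\circ\phi_H^s\,ds$. Cartan's formula gives
$dS_t=(\phi_H^t)^*\lambda-\lambda$, which is the required condition.

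The isotopy $\hat\phi_K^t$ is generated by the horizontal lift of $X_{K_t}$ plus
rotation of the fibres at speed $2\pi K_t$. Since $\hat\phi_H^t$ preserves the
connection, it carries this vector field to the one associated with
$K_t\circ(\phi_H^t)^{-1}$. Hence
$\hat\phi^t_{H\sharp K}=\hat\phi_H^t\hat\phi_K^t$.

\section{The quasimorphisms}\label{sec:qm}

In this section we prove Theorem~\ref{thm:qm}. Fix $k\ge2$ and put $p=k-1$.

\subsection{Closed one-forms and their periods}

Let $\nabla$ be the induced connection on $E^{\otimes k}$, and set
\[V=\{\alpha\in\Omega^1(\bS^2;E^{\otimes k}) : d_\nabla\alpha=0\},\qquad
\langle\alpha,\beta\rangle=i\int_{\bS^2}\alpha\wedge\bar\beta.\]
Here the forms are smooth, and their coefficients are paired by the metric of
$E^{\otimes k}$. This is a Hermitian form on $V$. Pushing forward by
$(\hat\phi_H^t)^{\otimes k}$ gives linear automorphisms $U_H^t$ of $V$ which
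preserve $\langle\cdot,\cdot\rangle$ and satisfy $U^t_{H\sharp K}=U_H^tU_K^t$.

Off the north pole, $a\,d\theta$ is a smooth primitive of $\omega$, so there is
a unitary trivialization in which $\nabla=d-2\pi ika\,d\theta$. For
$j=1,\dots,p$, the section $\sigma_j=e^{2\pi ij\theta}$ is parallel along the
circle $C_j=\{a=j/k\}$. Define the \emph{period map}
\[P=(P_1,\dots,P_p):V\to\bC^p,\qquad P_j\alpha=\int_{C_j}\alpha/\sigma_j.\]

\begin{prop}\label{prop:key}
If $\alpha\in V$ and $P\alpha=0$, then $\langle\alpha,\alpha\rangle\le0$.
Moreover, $V$ contains a positive definite subspace of dimension $p$.
\end{prop}

\begin{proof}
Away from the poles write $\alpha=u\,d\theta+v\,da$, and let $u_j(a)$, $v_j(a)$,
$j\in\Z$, be the Fourier coefficients of $u,v$ in $\theta$. Then
$P_j\alpha=u_j(j/k)$. The equation $d_\nabla\alpha=0$ reads
$\partial_au=\partial_\theta v-2\pi ikav$, that is,
\begin{equation}\label{eq:closed}
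u_j'=2\pi i(j-ka)\,v_j\qquad(j\in\Z).
\end{equation}
Since $\alpha$ is bounded in the round metric, $u=O(\rho)$ and $v=O(1/\rho)$,
where $\rho=\sqrt{a(1-a)}$. In particular $\sum_j|u_j||v_j|$ is bounded on
$(0,1)$. As $i\alpha\wedge\bar\alpha=2\re(iv\bar u)\,\omega$, Parseval's
identity, Fubini's theorem and \eqref{eq:closed} give
\begin{equation}\label{eq:form}
\langle\alpha,\alpha\rangle=\sum_{j\in\Z}\int_0^12\re(iv_j\bar u_j)\,da
=\frac1{2\pi}\sum_{j\in\Z}\int_0^1\frac{(|u_j|^2)'}{j-ka}\,da.
\end{equation}

Suppose that $P\alpha=0$. Then each function $|u_j|^2/(j-ka)$ is smooth on
$(0,1)$, and it tends to $0$ at both endpoints. The latter follows from
$u_j=O(\rho)$, except for $j=0$ at $a=0$ and for $j=k$ at $a=1$. In those two
cases, integrating \eqref{eq:closed} gives $u_0=O(a^{3/2})$ and
$u_k=O((1-a)^{3/2})$, which suffices. Integration by parts now yields
\[\langle\alpha,\alpha\rangle
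=-\frac k{2\pi}\sum_{j\in\Z}\int_0^1\frac{|u_j|^2}{(j-ka)^2}\,da\ \le\ 0.\]

For the second assertion, choose bump functions $b_1,\dots,b_p:(0,1)\to[0,1]$
with disjoint compact supports, such that $b_j$ equals $1$ near $j/k$, is
non-decreasing to the left of this point and is non-increasing to its right. The
forms
\[\alpha_j=e^{2\pi ij\theta}\Big(b_j\,d\theta+\frac{b_j'}{2\pi i(j-ka)}\,da\Big)\]
are smooth and satisfy \eqref{eq:closed}. They are pairwise orthogonal because
their supports are disjoint, and $\langle\alpha_j,\alpha_j\rangle>0$ by
\eqref{eq:form}.
\end{proof}

\subsection{The rotation number}

A \emph{positive frame} is a linear map $e:\bC^p\to V$ with
$\langle ex,ex\rangle>0$ for all $x\ne0$. By Proposition~\ref{prop:key},
positive frames exist, and the $p\times p$ matrix $Pe$ is invertible for each of
them. If $e$ is a positive frame, then so is $U_H^te$. We may therefore define
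\[r_e(H)=\frac1{2\pi}\Big[\arg\det(PU_H^te)\Big]_{t=0}^{t=1},\]
using a branch of the argument which is continuous in $t$.

\begin{lem}\label{lem:frames}
For any positive frames $e,e'$ and any $H\in\cH$, we have
$|r_e(H)-r_{e'}(H)|\le p/2$.
\end{lem}

\begin{proof}
Define the matrix $\Gamma$ by $\langle ex,e'y\rangle=y^*\Gamma x$, and put
\[A_t=PU_H^te,\qquad B_t=PU_H^te',\qquad M_t=(B_t^*)^{-1}\Gamma A_t^{-1}.\]
For $x\neq0$, the forms $\alpha=U_H^teA_t^{-1}x$ and $\beta=U_H^te'B_t^{-1}x$
both have period vector $x$, so $\langle\alpha-\beta,\alpha-\beta\rangle\le0$ by
Proposition~\ref{prop:key}. Since $U_H^t$ preserves the Hermitian form,
\[2\re(x^*M_tx)=2\re\langle\alpha,\beta\rangle
\ge\langle\alpha,\alpha\rangle+\langle\beta,\beta\rangle>0.\]
Thus all eigenvalues of $M_t$ have positive real part. The sum of their
principal arguments is a continuous argument of $\det M_t$ with values in
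$(-p\pi/2,p\pi/2)$, so it changes by less than $p\pi$ between $t=0$ and $t=1$.
This change equals $2\pi(r_{e'}(H)-r_e(H))$, because
$\det M_t=\det\Gamma/(\overline{\det B_t}\,\det A_t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qm}]
\textbf{Step 1: definition and defect.} Fix a positive frame $e$. The function
$(s,t)\mapsto\det(PU_H^sU_K^te)$ is continuous and nowhere zero on $[0,1]^2$.
Comparing the diagonal with the sides $\{s=0\}$ and $\{t=1\}$ gives
\[r_e(H\sharp K)=r_e(K)+r_{U_K^1e}(H).\]
By Lemma~\ref{lem:frames}, $r_e$ is a quasimorphism on $\cH$ of defect at most
$p/2$. Hence
\[\nu_k(H):=\frac1{kp}\lim_{n\to\infty}\frac{r_e(H^{\sharp n})}n\]
is a homogeneous quasimorphism of defect at most $2/k$.

\medskip\noindent
\textbf{Step 2: Lagrangian control.} Suppose that $H=c_j$ on $[0,1]\times C_j$
for every $j$. Then $\phi_H^t$ restricts to an orientation-preserving
diffeomorphism of $C_j$. By \eqref{eq:lift}, its lift to $E^{\otimes k}$ takes
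the parallel section $\sigma_j$ to $e^{2\pi ikc_jt}\sigma_j$. Therefore
$P_jU_H^t=e^{2\pi ikc_jt}P_j$, and so $r_e(H^{\sharp n})=nk\sum_jc_j$. This is
the second property.

\medskip\noindent
\textbf{Step 3: descent to $\Ham(\bS^2,\omega)$.} Suppose that $\phi_K^1=\id$.
We claim that $\nu_k(K)$ does not depend on $k$. Since
$\pi_1\Ham(\bS^2,\omega)=\Z/2$, the loop generated by $K\sharp K$ is
contractible. So there is a smooth family $K^s\in\cH$, $s\in[0,1]$, with
$K^0=0$, $K^1=K\sharp K$ and $\phi^1_{K^s}=\id$ for all $s$. The automorphism
$\hat\phi^1_{K^s}$ of $E$ covers the identity and preserves the connection, so
it is multiplication by a constant $e^{2\pi ic(s)}$. We take $c$ continuous with
$c(0)=0$; it does not involve $k$.

The time-one map of $(K^s)^{\sharp n}$ acts on $V$ by the scalar
$e^{2\pi inkc(s)}$. Thus $r_e((K^s)^{\sharp n})-nkp\,c(s)$ is an integer. It is
continuous in $s$ and vanishes at $s=0$, so it vanishes at $s=1$. Hence
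$2\nu_k(K)=\nu_k(K^1)=c(1)$, which proves the claim.

The homogeneous quasimorphism $\nu_k-\nu_l$ therefore vanishes on the kernel of
$H\mapsto\phi^1_H$. It descends to a homogeneous quasimorphism $\delta_{k,l}$ on
$\Ham(\bS^2,\omega)$, of defect at most $2/k+2/l$.

\medskip\noindent
\textbf{Step 4: continuity.} Let $\varepsilon=\min(1/k,1/l)$. Any smooth closed
disc of area less than $\varepsilon$ can be moved into $\{a<\varepsilon\}$ by a
Hamiltonian diffeomorphism. By Step 2, both $\nu_k$ and $\nu_l$ vanish on
Hamiltonians supported in $\{a<\varepsilon\}$. As $\delta_{k,l}$ is conjugation
invariant, Theorem~\ref{thm:EPP} applies and gives the third property.
\end{proof}

\section{Non-perfectness of the kernel of Calabi and of Hameo}\label{sec:main}

We now prove Theorem~\ref{thm:main}, by finding a flow $T^t$ in the kernel of
Calabi and a homomorphism $\chi:G\to\R$ with $\chi(T^t)=t$.

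\subsection{An oscillating twist}

Choose a smooth function $b:\R\to[0,1]$ supported in $(-\frac14,\frac14)$ with
$b(0)=1$, and put $w(x)=b(x)-b(x-\frac12)$. For $n\ge2$ define
\[h_n(a)=\frac1n\sum_{\substack{2^{n-1}<m<2^n\\ m\text{ odd}}}w(4^na-m).\]
The sum has $2^{n-2}$ terms, whose supports are disjoint. So $h_n$ is supported
in $(2^{-n-1},2^{-n})$, has integral zero, and satisfies $|h_n|\le1/n$. Let
$h=\sum_{n\ge2}h_n$, a smooth function on $(0,1]$. For $t\in\R$, let $T^t$ be
the homeomorphism of $\bS^2$ which fixes the poles and is given elsewhere by
\[T^t(a,\theta)=(a,\theta-th'(a)).\]

\begin{prop}\label{prop:twist}
For every $t\in\R$ we have $T^t\in\Hameo(\D^2,\omega)$ and $\Cal(T^t)=0$.
Moreover,
\begin{equation}\label{eq:value}
\delta_{4^n,\,2\cdot4^n}(T^t)=\frac{t}{4^n-1}\cdot\frac{2^{n-2}}n
\qquad(n\ge2).
\end{equation}
\end{prop}

\begin{proof}
The smooth Hamiltonians $H_N=t\sum_{n=2}^Nh_n(a)$ are supported in
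$\{a\le1/4\}$, have integral zero, and converge uniformly. For every $s$, the
maps $\phi^s_{H_N}$ and $T^{st}$ preserve the cap $\{a\le2^{-N-1}\}$ and agree
outside it. Hence $\phi^s_{H_N}\to T^{st}$ in $C^0$, uniformly in $s$. This
proves the first two assertions.

Next we claim that, when $k$ is a power of $2$,
\[\sum_{j=1}^{k-1}h_n(j/k)=
\begin{cases}2^{n-2}/n&\text{if }k=4^n,\\0&\text{otherwise.}\end{cases}\]
Indeed, the contribution of each odd $m$ is $1/n$ times the sum of $w$ over the
set $\frac{4^n}k\Z-m$.
\begin{itemize}
\item If $k<4^n$, this set consists of odd integers, where $w$ vanishes.
\item If $k=4^n$, it is $\Z$, and the sum is $w(0)=1$.
\item If $k>4^n$, it is invariant under translation by $\frac12$, so the two
terms of $w$ cancel in the sum.
\end{itemize}
Since $2\cdot4^n$ is not a power of $4$, Lagrangian control gives, for $N\ge n$,
\[\nu_{4^n}(H_N)=\frac t{4^n-1}\cdot\frac{2^{n-2}}n,\qquad
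\nu_{2\cdot4^n}(H_N)=0.\]
Letting $N\to\infty$ and using $C^0$-continuity, we obtain \eqref{eq:value}.
\end{proof}

\subsection{The disc and the sphere}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $W$ be the vector space of real sequences modulo bounded sequences. Each
quasimorphism $4^n\delta_{4^n,\,2\cdot4^n}$ has defect at most $3$, so
\[\Phi:G\to W,\qquad
\Phi(g)=\big(4^n\delta_{4^n,\,2\cdot4^n}(g)\big)_{n\ge2},\]
is a homomorphism. By \eqref{eq:value} we have $\Phi(T^t)=t\,\Phi(T^1)$, and
$\Phi(T^1)\ne0$ because $2^{n-2}/n\to\infty$. Choose a linear functional
$\Lambda:W\to\R$ with $\Lambda(\Phi(T^1))=1$. Then $\chi=\Lambda\circ\Phi$ is a
homomorphism $G\to\R$ with $\chi(T^t)=t$. It is thus surjective on every
subgroup of $G$ which contains all the $T^t$. By Proposition~\ref{prop:twist},
both groups in the theorem are such subgroups.
\end{proof}

\begin{rem}
The functional $\Lambda$ comes from Zorn's lemma, as do the surjections in
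\cite{Sub}. Non-perfectness needs only the explicit homomorphism $\Phi$.
\end{rem}

\section{Extensions of Calabi}\label{sec:cal}

We follow the argument of \cite[Sec.~5]{Sub}, with the $\nu_k$ in place of the
link invariants. We use Banyaga's theorem \cite{Ban}, and the $C^0$-density of
$\Diff_{\mathrm c}(\D^2,\omega)$ in $\Homeo_{\mathrm c}(\D^2,\omega)$
\cite{Oh,Sik}, which shows that the latter is a subgroup of $G$.

\begin{proof}[Proof of Theorem~\ref{thm:cal}]
A Hamiltonian $H$ on $\D^2$ vanishes on the equator, so $\nu_2(H)=0$ and
$\delta_{k,2}(\phi_H^1)=\nu_k(H)$. Hence $\delta_{k,2}$ has defect at most $2/k$
on $\Diff_{\mathrm c}(\D^2,\omega)$, and by density also on
$\Homeo_{\mathrm c}(\D^2,\omega)$. It follows that
$\Psi=(\delta_{k,2})_{k\ge2}$ is a homomorphism from
$\Homeo_{\mathrm c}(\D^2,\omega)$ to the space $W_0$ of real sequences modulo
sequences tending to zero.

Let $\mathbf 1\in W_0$ be the class of $(1,1,\dots)$. On
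$\Diff_{\mathrm c}(\D^2,\omega)$, the homomorphism $\Psi-\Cal\cdot\mathbf 1$
vanishes on the perfect group $\ker(\Cal)$. It also vanishes on $\phi^1_H$ when
$H$ is a function of $a$, by Lagrangian control and convergence of Riemann sums.
Such maps realize every value of $\Cal$, so $\Psi=\Cal\cdot\mathbf 1$ on all of
$\Diff_{\mathrm c}(\D^2,\omega)$.

Choose a linear functional $\Lambda_0:W_0\to\R$ with $\Lambda_0(\mathbf 1)=1$.
The homomorphism $\chi$ of Section~\ref{sec:main} vanishes on the perfect group
$\Ham(\bS^2,\omega)$. So the homomorphisms $\Lambda_0\circ\Psi+s\chi$, $s\in\R$,
all extend $\Cal$, and they take different values on $T^1$.
\end{proof}

\section{The two-term Weyl law}\label{sec:weyl}

This section is independent of Sections~\ref{sec:qm}--\ref{sec:cal}. We use the
following properties of the link invariants \cite[Thms.~7.6 and~7.7]{QHF}. Each
$\mu_k$ is a homogeneous quasimorphism on $\Ham(\bS^2,\omega)$ of defect at most
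$2/k$. For autonomous $H$, the quantity $\mu_k(H)=\mu_k(\phi^1_H)+\int H\omega$
is $1$-Lipschitz in the uniform norm, and it equals
$\frac1k\sum_{j=1}^kg(\frac j{k+1})$ when $H=g(a)$. On
$\Diff_{\mathrm c}(\D^2,\omega)$, the invariant $f_k=\mu_k-\mu_1$ equals
$\mu_k+\Cal$, so the next theorem also describes $k(f_k-\Cal)$.

\begin{thm}[{\cite[Thm.~1.3]{Sub}}]
For every $\psi\in\Ham(\bS^2,\omega)$, the sequence $k\mu_k(\psi)$ is bounded.
If $\psi=\phi_H^1$ for an autonomous Hamiltonian $H$ on $\D^2$ with finitely
many critical values, then $k\mu_k(\psi)\to\Cal(\psi)-\frac12\Ru(\psi)$.
\end{thm}

Here $\Ru$ is the Ruelle invariant. For $H$ as in the theorem,
$\Ru(\psi)=\int_\R n_H(\xi)\,d\xi$, where $n_H(\xi)$ counts the circles of the
regular level $H^{-1}(\xi)$, with sign $+$ if $H$ increases inwards and $-$
otherwise \cite[Prop.~2.9]{GG97}.

\begin{proof}
Boundedness follows from Banyaga's theorem, as in \cite{Sub}: modulo bounded
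sequences, $\psi\mapsto(k\mu_k(\psi))_k$ is a homomorphism from a perfect group
to an abelian group, and so it vanishes.

Now let $H$ be as in the statement. The complement of its critical levels is a
finite disjoint union of open annuli $A_i\subset\D^2$, each foliated by level
circles. Let $s:A_i\to(s_i^-,s_i^+)$ be the submersion giving the area which
such a circle encloses in $\D^2$. On $A_i$ write $H=g_i(s)+\text{const}$, with
$g_i(s)\to0$ as $s\to s_i^+$. Extend $g_i$ continuously to $[0,1]$, by a
constant on each side. It is monotone and is smooth away from two points, hence
absolutely continuous. The formula for the Ruelle invariant becomes
$\Ru(\psi)=\sum_ig_i(0)$.

Let $F_i$ be the continuous function on $\bS^2$ equal to $g_i(s)$ on $A_i$, to
$g_i(0)$ on the inner side of $A_i$, and to $0$ on the outer side. The function
$H-\sum_iF_i$ is continuous, takes finitely many values, and vanishes outside
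$\D^2$. Thus $H=\sum_iF_i$, and $\Cal(\psi)=\sum_i\int_0^1g_i$.

Approximate each $g_i$ uniformly by a smooth $\tilde g_i$ whose derivative has
compact support in $(s_i^-,s_i^+)$. The corresponding functions $\tilde F_i$ are
smooth, and their flows have disjoint supports, so they commute. By action-angle
coordinates and Moser's theorem, $\tilde F_i$ is the pullback of $\tilde g_i(a)$
by an element of $\Ham(\bS^2,\omega)$. Additivity on commuting elements,
conjugation invariance and passage to the limit give
$k\mu_k(H)=\sum_i\sum_{j=1}^kg_i(\frac j{k+1})$. Write $\{x\}$ for the
fractional part of $x$. Since $g_i(1)=0$, integration by parts gives
\[k\mu_k(H)-(k+1)\Cal(\psi)=\sum_i\int_0^1\{(k+1)s\}\,g_i'(s)\,ds.\]
The functions $\{(k+1)s\}$ converge weak-$*$ in $L^\infty$ to $\frac12$, so the
right side tends to $-\frac12\sum_ig_i(0)=-\frac12\Ru(\psi)$. The left side is
$k\mu_k(\psi)-\Cal(\psi)$.
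\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{Ban} A.~Banyaga, Sur la structure du groupe des diff\'eomorphismes qui
pr\'eservent une forme symplectique, \emph{Comment. Math. Helv.} 53 (1978).

\bibitem{BG} J.~Barge and \'E.~Ghys, Cocycles d'Euler et de Maslov,
\emph{Math. Ann.} 294 (1992).

\bibitem{CG} D.~Cristofaro-Gardiner, Symplectic Weyl laws, arXiv:2512.05454.

\bibitem{QHF} D.~Cristofaro-Gardiner, V.~Humili\`ere, C.~Y.~Mak, S.~Seyfaddini
and I.~Smith, Quantitative Heegaard Floer cohomology and the Calabi invariant,
\emph{Forum Math. Pi} 10 (2022).

\bibitem{Sub} D.~Cristofaro-Gardiner, V.~Humili\`ere, C.~Y.~Mak, S.~Seyfaddini
and I.~Smith, Subleading asymptotics of link spectral invariants and
homeomorphism groups of surfaces, arXiv:2206.10749.

\bibitem{CGHS} D.~Cristofaro-Gardiner, V.~Humili\`ere and S.~Seyfaddini, Proof
of the simplicity conjecture, \emph{Ann. of Math.} 199 (2024).

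\bibitem{DM} P.~Deligne and G.~D.~Mostow, Monodromy of hypergeometric functions
and non-lattice integral monodromy, \emph{Publ. Math. IH\'ES} 63 (1986).

\bibitem{Edt} O.~Edtmair, An elementary alternative to PFH spectral invariants,
arXiv:2207.12553.

\bibitem{EP} M.~Entov and L.~Polterovich, Calabi quasimorphism and quantum
homology, \emph{Int. Math. Res. Not.} (2003), no.~30.

\bibitem{EPP} M.~Entov, L.~Polterovich and P.~Py, On continuity of
quasimorphisms for symplectic maps, with an appendix by M.~Khanevsky, in
\emph{Perspectives in analysis, geometry, and topology}, Progr. Math. 296,
Birkh\"auser, 2012. Numbering as in arXiv:0904.1397.

\bibitem{Fat} A.~Fathi, Structure of the group of homeomorphisms preserving a
good measure on a compact manifold, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 13
(1980).

\bibitem{GG97} J.-M.~Gambaudo and \'E.~Ghys, Enlacements asymptotiques,
\emph{Topology} 36 (1997).

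\bibitem{GG04} J.-M.~Gambaudo and \'E.~Ghys, Commutators and diffeomorphisms of
surfaces, \emph{Ergodic Theory Dynam. Systems} 24 (2004).

\bibitem{GG05} J.-M.~Gambaudo and \'E.~Ghys, Braids and signatures,
\emph{Bull. Soc. Math. France} 133 (2005).

\bibitem{Kos} B.~Kostant, Quantization and unitary representations, in
\emph{Lecture Notes in Math.} 170, Springer, 1970.

\bibitem{MT} C.~Y.~Mak and I.~Trifa, Hameomorphism groups of positive genus
surfaces, arXiv:2306.06377.

\bibitem{Oh} Y.-G.~Oh, $C^0$-coerciveness of Moser's problem and smoothing area
preserving homeomorphisms, preprint, 2006.

\bibitem{OM} Y.-G.~Oh and S.~M\"uller, The group of Hamiltonian homeomorphisms
and $C^0$-symplectic topology, \emph{J. Symplectic Geom.} 5 (2007).

\bibitem{Pol} L.~Polterovich, \emph{The geometry of the group of symplectic
diffeomorphisms}, Birkh\"auser, 2001.

\bibitem{PS} L.~Polterovich and E.~Shelukhin, Lagrangian configurations and
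Hamiltonian maps, \emph{Compos. Math.} 159 (2023).

\bibitem{Py} P.~Py, Quasi-morphismes et invariant de Calabi,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 39 (2006).

\bibitem{Sik} J.-C.~Sikorav, Approximation of a volume-preserving homeomorphism
by a volume-preserving diffeomorphism, preprint, 2007.

\end{thebibliography}
}

\end{document}
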